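\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{Lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{main}{Main Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\Sp}{\mathcal{S}_p}
\newcommand{\E}{\mathcal{E}}
\newcommand{\Ra}{\mathcal{R}}
\newcommand{\La}{\mathcal{L}}
\newcommand{\ff}{\mathbf{f}}
\newcommand{\hf}{\hat{f}}
\newcommand{\hu}{\hat{u}}
\newcommand{\al}{\alpha}
\newcommand{\la}{\lambda}
\newcommand{\eps}{\varepsilon}
\newcommand{\sm}{\setminus}
\newcommand{\ol}{\overline}
\DeclareMathOperator{\Res}{Res}
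\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Rea}{Re}

\begin{document}

\title[Dynatomic curves for cubic polynomials]{Dynatomic curves for cubic
polynomials\\ with a periodic critical point}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Milnor's curve $\mathcal{S}_p$ consists of the cubic polynomials with a marked
critical point of period $p$. Arfeux and Kiwi proved that $\mathcal{S}_p$ is
irreducible and asked whether the dynatomic curves over $\mathcal{S}_p$ are
irreducible too. We show that they are, for all $p$ and all periods. More
precisely, the Galois group of all preperiodic points over the function field
of $\mathcal{S}_p$ consists of all permutations that commute with the dynamics.
The proof rests on an algorithm for co-periodic angles, reminiscent of the use of
co-periodic comajors in the Lavaurs algorithm for cubic symmetric polynomials.
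\end{abstract}

\maketitle

\section{Introduction}

Throughout, $\C$ is the complex plane, $\D$ is the open unit disk, and angles
are elements of $\R/\Z$. The $n$-th iterate of a polynomial $f$ is $f^n$, and
its filled Julia set is $K_f$. Periods and preperiods are always exact.

Marking a point of period $n$ in a one-parameter family of polynomials produces
a \emph{dynatomic curve}, the dynamical counterpart of a modular curve. For the
family $z^2+c$ these curves are irreducible by a theorem of Bousch \cite{bou92};
see \cite{ls94,mor96,bt14} for other proofs and generalizations. Gao
\cite{gao16} and Doyle \cite{doy19} treated preperiodic points. By
\cite[Theorem 1.8]{doy19}, the Galois group of all preperiodic points of
$z^2+c$ over $\C(c)$ consists of all permutations commuting with the map.
Curves of marked cycles over the quadratic rational maps with a critical
$2$-cycle are studied in \cite{dmst24}.

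In degree three, the role of the quadratic family is played by Milnor's curves
\cite{mil09}. The curve $\Sp\subset\C^2$ consists of the polynomials
\[
f_{a,v}(z)=(z-a)^2(z+2a)+v
\]
for which the critical point $a$ has period $p$. The orbit of $a$ is the
\emph{marked cycle}. Arfeux and Kiwi \cite{ak23} proved that $\Sp$ is
irreducible, and asked in \cite[Section 1]{ak23} whether the dynatomic curves
over $\Sp$ are irreducible. In this paper we answer their question.

Let $Y_{p,n}\subset\Sp\times\C$ be the closure of the set of pairs $(f,z)$ such
that $z$ has period $n$ and is not in the marked cycle (the last condition
matters only if $n=p$). Write $\ff$ for $f_{a,v}$ regarded as a polynomial over
the function field $\K=\C(\Sp)$.

\begin{main}
Let $p\ge1$. Every permutation of the preperiodic points of $\ff$ in $\ol{\K}$
that commutes with $\ff$ is induced by an element of
$\mathrm{Gal}(\ol{\K}/\K)$. In particular, $Y_{p,n}$ is irreducible for every
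$n\ge1$. The Galois group of $Y_{p,n}\to\Sp$ is the wreath product
$(\Z/n\Z)\wr\mathrm{Sym}(r)$, where $r$ is the number of non-marked cycles of
period $n$.
\end{main}

Our approach resembles the way Blokh, Oversteegen, Selinger, Timorin and Vejandla
\cite{bostv} handle cubic symmetric polynomials, another family with one free
critical orbit. They organize the parameter space by \emph{co-periodic} leaves,
obtained from the member of a periodic orbit that is closest to criticality.
Their Lavaurs-type theorem comes from following a region between periodic
leaves, which maps one-to-one until it meets a critical set. We use a device
similar to the latter to code cycles by angles (Lemma \ref{l:code}), and one
similar to the former to choose
a co-periodic parameter ray along which a given cycle merges with a simpler one
(Theorem \ref{t:flip}). Changing one symbol of an itinerary at a parabolic
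parameter goes back to \cite{ls94} (see also \cite{bt14}), and the choice of a
symbol with the longest return time is taken from \cite{ak23}.

The resulting algorithm stops at one of \emph{two} cycles, and joining them
takes a separate argument. This difficulty is real. For the cubic family
$z(z-a)^2$, in which the critical point $a$ is prefixed, the product
$\prod(x-a)$ over a non-zero cycle equals $\pm1$. The sign is preserved by
monodromy, and the analog of the Main Theorem fails. The two signs correspond
to the types D and B of \cite{bostv}.

\section{Cubic polynomials: classical definitions}

We refer to \cite{dh84,mil06} for the basic theory of polynomial dynamics. The
integer $p\ge1$ is fixed from now on.

\subsection{The curve $\Sp$}

The map $f=f_{a,v}$ has the \emph{marked} critical point $a$ and the
\emph{free} critical point $-a$. We have $f(a)=f(-2a)=v$ and
$f(-a)=f(2a)=b$, where $b=4a^3+v$.

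\begin{theorem}[\cite{mil09,ak23}]\label{t:ak}
The set $\Sp\subset\C^2$ is a smooth irreducible affine curve.
\end{theorem}

\begin{Lemma}\label{l:size}
The function $a$ is proper on $\Sp$. If $f\in\Sp$ and $|a|$ is large, then
$-a$ escapes to infinity. As $a\to\infty$, every $z\in K_f$ satisfies
$z/a=1+o(1)$ or $z/a=-2+o(1)$, uniformly.
\end{Lemma}

\begin{proof}
Let $M$ be the maximum of $|z|$ on $K_f$; then $|v|\le M$. Evaluating
$f(z)=z^3-3a^2z+2a^3+v$ where the maximum is attained gives
$M^3\le3|a|^2M+2|a|^3+2M$. Hence $M\le\max(3|a|,2)$. This implies properness,
and $|b|>M$ for large $|a|$. Finally, for $z\in K_f$ we have
$(z/a-1)^2(z/a+2)=(f(z)-v)/a^3=O(|a|^{-2})$.
\end{proof}

For a preperiodic point $y$ of $\ff$, let $C_y$ be the normalization of $\Sp$
in the field $\K(y)$. It is a smooth connected affine curve, on which $y$ and
all its forward images are regular functions.

\begin{corollary}\label{c:zeros}
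If $z$ is $y$ or a forward image of $y$, then $z+a$ and $z-2a$ have the same
number of zeros on $C_y$ as $a$, counting multiplicities. This number is
positive.
\end{corollary}

\begin{proof}
By Lemma \ref{l:size}, these three functions have poles of the same order at
every puncture of $C_y$.
\end{proof}

\subsection{Rays and escape regions}

The following facts can be found in \cite[Section 5]{mil09} and
\cite[Section 3]{ak23}. Let $g_f$ be the Green function of $f\in\Sp$, let
$B_f$ be the B\"ottcher coordinate, and let $R_f(\al)$ be the external ray of
angle $\al$.

Suppose that $h=g_f(-a)>0$. Then $f$ is hyperbolic, and all non-marked cycles
are repelling. The set $\{g_f<h\}$ consists of two disks $D_l\ni a$ and $D_s$,
whose closures meet at $-a$. They are mapped onto $\{g_f<3h\}$ with degrees
$2$ and $1$, respectively. Thus exactly one point never leaves $D_s$; it is a
fixed point, denoted by $\gamma$.

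Two rays, of angles $u$ and $u+\frac13$, crash into $-a$, and $b$ lies on the
ray of angle $3u$. Rays with angles in the \emph{short} arc
$I_s=(u,u+\frac13)$ enter $D_s$, and rays with angles in the \emph{long} arc
$I_l=(u+\frac13,u+1)$ enter $D_l$. The ray $R_f(\al)$ is smooth if and only if
the orbit of $\al$ under tripling avoids $u$ and $u+\frac13$. More precisely,
$\psi_f(w)=B_f^{-1}(e^w)$ extends holomorphically to the half-plane $\Rea w>0$
with the slits
\begin{equation}\label{e:slit}
\{x+2\pi i\vartheta: 0<x\le3^{-i_0}h\},\qquad
3^{i_0}\vartheta\in\{u,u+\tfrac13\}+\Z,\quad i_0\ge0,
\end{equation}
removed. There $g_f(\psi_f(w))=\Rea w$ and $f(\psi_f(w))=\psi_f(3w)$. If $h=0$,
there are no slits.

\begin{definition}[Itinerary]
The \emph{itinerary} of $z\in K_f$ is the sequence of letters $s,l$ that
records the disks visited by the orbit of $z$. The itinerary of a smooth ray
is defined in the same way, using the arcs $I_s$ and $I_l$.
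\end{definition}

A smooth ray has the same itinerary as its landing point. The components of
$\{f\in\Sp:h>0\}$ are called \emph{escape regions}. On each of them,
$\Phi(f)=B_f(2a)=e^{h+2\pi i(u+2/3)}$ is a finite unbranched covering of
$\C\sm\ol{\D}$. Periodic points can be continued along any path in an escape
region, and their itineraries do not change. A \emph{parameter ray} is a
maximal arc in an escape region on which $u$ is constant. It is
\emph{co-periodic} if $u$ or $u+\frac13$ is periodic.

\begin{theorem}[\cite{dh84}; Appendix B \cite{gm93}; Section 18 \cite{mil06}]
\label{t:dh}
A smooth ray of period $n$ lands at a repelling or parabolic periodic point.
If the point is repelling, then for all nearby maps the ray of the same angle
is smooth and lands at the continuation of this point. If $K_f$ is connected
and the point is parabolic of period $m$, then its multiplier is a primitive
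root of unity of order $n/m$.
\end{theorem}

Suppose that $f\in\Sp$ has a parabolic cycle of period $m$ whose multiplier has
order $q$, and set $n=mq$. Only the critical point $-a$ is available to this
cycle. This has the following standard consequences \cite{dh84,mil06}.

\begin{itemize}
\item[(P1)] The orbit of $-a$ is infinite. All cycles other than the marked and
the parabolic one are repelling, and every bounded Fatou component lies in the
basin of one of these two cycles.
\item[(P2)] For every $j\ge1$, each point of the parabolic cycle is a root of
$f^{jn}(z)-z$ of multiplicity $q+1$.
\item[(P3)] On each component of the immediate parabolic basin, $f^n$ is
conformally conjugate to the map $(3z^2+1)/(z^2+3)$ of $\D$. The only fixed
point of this rational map is $1$.
\end{itemize}

\subsection{Monodromy}

Fix a multiple $N$ of $p$, and for $k\ge0$ set
\[
P_k(f)=\{z:f^{k+N}(z)=f^k(z)\}.
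\]
Outside a finite subset of $\Sp$, these sets form an unbranched covering. Its
monodromy group $G_k$ is the Galois group of $P_k(\ff)$ over $\K$. Clearly,
$G_k$ is contained in the group $A_k$ of all permutations of $P_k$ that commute
with the map and fix $a$. Our goal is to prove that $G_k=A_k$.

\begin{definition}[Linked cycles]
An element of $G_0$ is a \emph{swap} of two distinct cycles if it interchanges
them and fixes all other points. It is a \emph{rotation} of a cycle if it
permutes this cycle transitively and fixes all other points. Two cycles are
\emph{linked} if they coincide or $G_0$ contains a swap of them.
\end{definition}

Conjugating one swap by another shows that being linked is an equivalence
relation.

\section{Local monodromy: preliminaries}

Let $t\mapsto f_t$ be a local parametrization of $\Sp$ near $f=f_0$. Dots
denote derivatives at $t=0$. The next lemma is an instance of Epstein's
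transversality principles; we prove it by the method of \cite{eps99,bt14}.

\begin{Lemma}\label{l:trans}
The following statements hold.
\begin{enumerate}
\item If $x$ has period $n$ and multiplier $1$, then $\partial_tf_t^n(x)\ne0$
at $t=0$.
\item If $x$ is a fixed point whose multiplier $\la\ne1$ is a root of unity,
then the multiplier $\la(t)$ of its continuation satisfies $\dot\la\ne0$.
\item If $-a$ is strictly preperiodic, and $z(t)$ is the continuation of
$b(0)$ as a preperiodic point, then $\dot z\ne\dot b$.
\end{enumerate}
\end{Lemma}

In case (3) the continuation exists: there are no parabolic cycles, and the
non-periodic part of the orbit of $b$ contains no critical points.

\begin{proof}
In all cases $-a$ is not periodic, so $a\ne0$. Let $\Lambda$ be the union of
the marked cycle and the forward orbit of $x$ (of $b$ in case (3)). Set
$\Lambda^+=\Lambda\cup\{b\}$. Then $-a\notin\Lambda$, and $b\in\Lambda$ only in
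case (3).

For a finite set $F$, let $V(F)$ be the $|F|$-dimensional space of rational
functions that vanish at $\infty$ and have only simple poles, all in $F$. Set
$V=V(\Lambda)$ in cases (1) and (3), and $V=V(\Lambda)\oplus\C(z-x)^{-2}$ in
case (2). Define
\[
\La\varphi(z)=\sum_{f(y)=z}\frac{\varphi(y)}{f'(y)^2}.
\]
Then $1-\La$ maps $V$ to $V(\Lambda^+)$; in case (2) the double poles cancel.

We claim that $1-\La$ is injective. Suppose that $\varphi=\La\varphi$. Then
$\int_E|\varphi|\le\int_{f^{-1}(E)}|\varphi|$ for every measurable $E$. Take a
large disk $\Omega$, so that $\Lambda\subset f^{-1}(\Omega)\Subset\Omega$, and
let $J$ be the integral of $|\varphi|$ over $\Omega\sm f^{-1}(\Omega)$. If all
poles are simple, then $E=\Omega$ gives $J=0$. In case (2), take
$E=\Omega\sm\{|z-x|<r\}$. As $|\la|=1$, the preimage of $\{|z-x|<r\}$ contains
the disk of radius $r-O(r^2)$ about $x$. Hence $J=O(r)$ as $r\to0$. In all
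cases $J=0$ and $\varphi=0$.

Set $\xi=\dot f$, a polynomial of degree at most one, and assume that the lemma
fails. Then there is $\eta:\Lambda^+\to\C$ with
\[
\eta(a)=\dot a,\quad \eta(b)=\xi(-a),\quad
\eta(f(y))=f'(y)\eta(y)+\xi(y)\ \ (y\in\Lambda).
\]
Indeed, $\xi(-a)=\dot b$. So in cases (2) and (3) we may take the velocities of
the points of $\Lambda^+$. In case (1) we do so outside the cycle of $x$, put
$\eta(x)=0$, and extend $\eta$ along this cycle by the last formula. The result
closes up because $\partial_tf_t^n(x)=0$. Note that
$(\eta(a),\eta(v))=(\dot a,\dot v)\ne(0,0)$.

Regard $\eta$ as a locally constant function near $\Lambda^+$, and let
$\langle\varphi,\eta\rangle$ be the sum of the residues of $\varphi\eta$ on
$\Lambda^+$. The function $\theta=(\eta\circ f-\xi)/f'$ is holomorphic near
$\Lambda\cup\{-a\}$ and agrees with $\eta$ on $\Lambda$; at $a$ this follows
from $\xi'(a)+f''(a)\dot a=0$. In case (2) we also have
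$\theta'(x)=-\dot\la/\la=0$. Changing variables in the residues, we get
\[
\langle\La\varphi,\eta\rangle
=\sum_{y\in\Lambda\cup\{-a\}}\Res_y\frac{\varphi\cdot(\eta\circ f)}{f'}
=\langle\varphi,\eta\rangle+\sum_{y\in\C}\Res_y\frac{\varphi\,\xi}{f'}
\]
for $\varphi\in V$. The last sum vanishes since $\varphi\xi/f'=O(z^{-2})$ at
infinity. Thus $\eta\ne0$ annihilates $(1-\La)V$.

In cases (2) and (3) we have $\dim V=|\Lambda^+|$, so $1-\La$ is onto, a
contradiction. In case (1) the image of $1-\La$ has codimension one. However,
the same computation with $\xi=0$ applies to the function $\eta_0$ that equals
$(f^j)'(x)$ at $f^j(x)$ and vanishes elsewhere. Since $\eta$ and $\eta_0$ are
linearly independent, this is again a contradiction.
\end{proof}

We can now describe the action of a small loop around $f_0$.

\begin{Lemma}\label{l:local}
Let $f_0\in\Sp$, and let $n$ divide $N$.
\begin{enumerate}
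\item A cycle of $f_0$ of period $n$ and multiplier $1$ splits into two cycles
of period $n$, and the loop acts on $P_0$ as their swap.
\item Let $f_0$ have a fixed point whose multiplier has order $n\ge2$. If a
cycle of $f_t$ of period $n$ is close to this point, then the loop acts on
$P_0$ as a rotation of this cycle.
\item If $-a\in P_k(f_0)$ has preperiod $k\ge1$, then the loop acts on $P_k$ as
the transposition of the two points close to $-a$.
\end{enumerate}
\end{Lemma}

\begin{proof}
In cases (1) and (2), the non-parabolic roots of $f_0^N(z)-z$ are simple and
are fixed by the loop. By (P2), the remaining roots of $f_t^N(z)-z$ are roots
of $f_t^n(z)-z$.

(1) By (P2) and Lemma \ref{l:trans}(1), near a point $x$ of the cycle the
equation $f_t^n(z)=z$ defines a curve $t=C(z-x)^2+\dots$ with $C\ne0$. The two
roots near $x$ lie in different cycles and are interchanged.

(2) Let $x(t)$ be the continuation of the fixed point $x$. The function
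$(f_t^n(z)-z)/(z-x(t))$ has a zero of order $n$ in $z$ for $t=0$, and equals
$\la(t)^n-1$ for $z=x(t)$. By Lemma \ref{l:trans}(2), its zero set is a curve
$t=C(z-x)^n+\dots$ with $C\ne0$. Its $n$ zeros form the given cycle and are
permuted transitively.

(3) The map $f_0$ has no parabolic cycles, $a\ne0$, and $b$ has preperiod
$k-1$. Therefore the points of $P_{k-1}(f_t)$ are holomorphic in $t$ and remain
distinct at $t=0$. Exactly one of them, $z(t)$, equals $b$ at $t=0$. The
preimages of the others are holomorphic in $t$ (those of $v$ are $a$ and
$-2a$). By Lemma \ref{l:trans}(3), $z(t)-b(t)$ has a simple zero, so the two
preimages of $z(t)$ near $-a$ are interchanged.
\end{proof}

\section{The rabbit escape region}

In this section we choose an escape region in which all non-marked cycles of
period at least two can be coded by angles of the same period.

Let $Q(Z)=Z^2+c_0$. For $p=1$ take $c_0=0$. For $p\ge2$ let $c_0$ be the center
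of the component of period $p$ attached to the main cardioid at internal angle
$1/p$ (the \emph{rabbit}). Let $\beta$ be the landing point of the zero ray of
$Q$, and let $\zeta$ be the other fixed point. The regulated tree $T\subset K_Q$
spanned by $\beta$ and the critical cycle has the following well-known
properties. It is forward invariant, and $\beta$ is an endpoint of it. Its only
periodic points are $\beta$, $\zeta$ and the points of the critical cycle. For
$p\ge2$, the set $T\sm\{\zeta\}$ has $p$ components, whose germs at $\zeta$ are
permuted cyclically. For $p=1$ we have $\zeta=0$.

In the coordinate $Z=3a(z-a)$, the map $f_{a,v}$ becomes
\[
F(Z)=Z^2+\eps Z^3+c,\qquad \eps=\frac1{9a^2},\quad c=3a(v-a).
\]
For $\eps=0$, the root $c_0$ of the equation $F^p(0)=0$ is simple by Gleason's
lemma \cite{dh84}. Hence it continues to a holomorphic solution $c(\eps)$. We
obtain maps $f_a\in\Sp$ with $v=a+c(\eps)/(3a)$, defined for large $|a|$. They
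form a neighborhood of a puncture of $\Sp$ and lie in an escape region $\E$.
Since $\Phi(f_a)^3=B_{f_a}(b)\sim4a^3$, the covering
$\Phi:\E\to\C\sm\ol\D$ has degree one. So $(h,u)$ are coordinates on $\E$.

For small $\eps$, the map $F$ is quadratic-like near $K_Q$, with a critical
point of period $p$. By continuity of straightening \cite{dh85}, it is hybrid
equivalent to $Q$. We keep the notation $T,\beta,\zeta$ for the corresponding
objects of $f_a$. As $T$ is connected and contains $a$, it lies in $D_l$. The
three fixed points of $f_a$ are $\beta$, $\zeta$ and $\gamma$.

Choose the base point $\hf=f_a$ with $|a|$ large (depending on $N$) and with
angle $\hu$ satisfying $0<\hu<3^{-N-1}$. Then no angle of period dividing $N$
lies in $(0,3\hu]$ or in $[\frac13,\frac13+\hu]$. In particular, all rays of
$\hf$ with such periods are smooth. In the rest of this section, $n\ge2$ is a
divisor of $N$. The itinerary of a ray of period $n$ is obtained from the
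ternary expansion of its angle by replacing $0$ with $s$, and $1,2$ with $l$.

\begin{Lemma}\label{l:code}
Every non-marked point of period $n$ of $\hf$ is the landing point of a ray of
period $n$.
\end{Lemma}

\begin{proof}
The map $\hf$ preserves the cyclic order of the rays and the branches of $T$ at
a repelling fixed point. Hence periodic rays landing at $\beta$ are fixed, and
those landing at $\zeta$ have period $p$ (for $p=1$ there are none). Since
$0\in I_l$, the ray $R_{\hf}(0)$ lands at a fixed point in $D_l$, which must be
$\beta$. Thus $T'=T\cup R_{\hf}(0)$ is connected and forward invariant.

Call a \emph{wedge} either of the two regions bounded by two rays of period $n$
with a common landing point. There are finitely many wedges. We claim that each
of them meets $T'$.

Suppose that a wedge $W$ with vertex $x$ is disjoint from $T'$. Then
$v\notin\ol W$. Also $b\notin\ol W$, because $b$ is joined to $R_{\hf}(0)$ by
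an equipotential arc with angles in $[0,3\hu]$, and this arc crosses no ray of
period $n$. So the branch of $\hf^{-1}$ taking $x$ to its periodic preimage
extends univalently over $\ol W$. It maps $W$ to a wedge of one third the
angular width. The new wedge is disjoint from $T'$, since $\hf(T')\subset T'$.
Repeating this gives infinitely many wedges, a contradiction.

It follows that at most one ray of period $n$ lands at any point outside $T$.
Such a landing point then has period $n$ and is not marked. A ray of period $n$
that lands on $T$ lands at $\zeta$, and then $n=p$. There are at most $p$ such
rays, since each wedge between adjacent ones contains a component of
$T'\sm\{\zeta\}$.

The $m$-th iterates of tripling and of $\hf$ have $3^m-1$ and $3^m$ fixed
points, respectively. Hence for $n\ge2$ there are as many angles of period $n$
as points of period $n$. We have discarded at most $p$ angles, and only if
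$n=p$. The remaining rays therefore land at all non-marked points of period
$n$.
\end{proof}

The closure of $D_s$ contains no critical values. Hence $D_l\cap\hf^{-1}(D_s)$
consists of two disks with disjoint closures.

\begin{Lemma}\label{l:E}
These disks can be labeled $E_1$, $E_2$ so that a ray of period $n$ whose
ternary expansion begins with the digits $d\,0$, where $d\in\{1,2\}$, lands in
$E_d$.
\end{Lemma}

\begin{proof}
The arc $J=(\frac23+\frac{\hu}3,\frac79+\frac{\hu}3)\subset I_l$ is mapped
bijectively onto $I_s$. The points of potential $h/3$ on the rays with angles
in $J$ thus form an arc that is mapped bijectively onto
$\partial D_s\sm\{-a\}$. This arc is the boundary of one of the two disks, with
one point removed. Call this disk $E_2$. A smooth ray enters $E_2$ if and only
if its angle is in $J$. An angle of period $n$ beginning with $20$ is in $J$,
and one beginning with $10$ is not.
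\end{proof}

The map $z\mapsto-z$ conjugates $f_{a,v}$ to $f_{-a,-v}$, and hence $f_a$ to
$f_{-a}$. This suggests the following definition.

\begin{definition}[Half-turn]
Continue a point of $P_0(\hf)$ along the path $f_{e^{\pi it}a}$,
$0\le t\le1$, and then apply $z\mapsto-z$. The resulting permutation $\tau$ of
$P_0(\hf)$ is the \emph{half-turn}.
\end{definition}

\begin{Lemma}\label{l:tau}
The half-turn commutes with $\hf$ and preserves itineraries. Moreover:
\begin{enumerate}
\item cycles $X,X'$ are linked if and only if $\tau(X),\tau(X')$ are linked;
\item $\tau$ takes periodic points in $E_1$ to $E_2$, and vice versa;
\item if $(n,p)\ne(2,2)$, then $\tau$ fixes a non-marked cycle of period $n$.
\end{enumerate}
\end{Lemma}

\begin{proof}
The first sentence is clear. Since $(a,v)\mapsto(-a,-v)$ is an automorphism of
$\Sp$ that lifts to the covering $P_0$, the permutation $\tau$ normalizes
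$G_0$. This gives (1).

The points $v,\beta,\zeta$ are $a+O(1/a)$, and the three fixed points sum to
zero. Hence $\gamma=-2a+O(1/a)$. The two other preimages of $\gamma$ satisfy
$(z-a)^2(z+2a)=\gamma-v$, so they are $a\pm i+o(1)$. One lies in each of the
two components of $D_l\cap f^{-1}(D_s)$, all along the path. A periodic point
stays in the same component as one of them. Continuation takes $a+i+o(1)$ to
$-a+i+o(1)$, and $z\mapsto-z$ takes this to $a-i+o(1)$. This proves (2).

The coordinate $Z$ and the parameter $\eps$ are unchanged by
$(a,z)\mapsto(-a,-z)$. So $\tau$ is the continuation along a small loop around
$\eps=0$. The cycles of $Q$ continue holomorphically across $\eps=0$ and are
therefore fixed by $\tau$. If $(n,p)\ne(2,2)$, then $Q$ has a non-critical
cycle of period $n$. This proves (3).
\end{proof}

\section{The linking algorithm}

In this section we show that all non-marked cycles of the same period are
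linked, and deduce that $G_0=A_0$.

\subsection{Preliminaries}

Let $\al$ be an angle of period $n$. Set $u_1=\al-\frac13$, and let
$\Ra\subset\E$ be the co-periodic parameter ray $u=u_1$. The angle $u_1$ is not
periodic. So, for a small $\delta>0$, the ray $R_f(\al)$ is smooth on the
sectors $u_1-\delta<u<u_1$ and $u_1<u<u_1+\delta$ of $\E$. Denote its landing
point by $x^-(f)$ on the first sector and by $x^+(f)$ on the second. By Theorem
\ref{t:dh} these are continuous branches of periodic points. Hence both extend
continuously to $\Ra$.

The next lemma is close to the landing results of \cite[Section 5]{ak23} and
\cite[Appendix A]{bm25}. We prove the form that we need by rescaling, in the
spirit of \cite{pz23}.

\begin{Lemma}\label{l:coll}
The parameter ray $\Ra$ lands at a map $f_0$ for which $R_{f_0}(\al)$ lands at
a parabolic point. As $f\to f_0$ along $\Ra$, both $x^-(f)$ and $x^+(f)$ tend
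to the parabolic cycle.
\end{Lemma}

\begin{proof}
Let $f_0$ be an accumulation point of $\Ra$ as $h\to0$. Then $K_{f_0}$ is
connected. The ray of angle $\al$ is not smooth for maps in $\Ra$. By Theorem
\ref{t:dh}, the landing point $z_0$ of $R_{f_0}(\al)$ is parabolic, and
$f_0^n(z)-z$ has a multiple root. Only finitely many maps in $\Sp$ have this
property, so $\Ra$ lands.

We treat $x^-$; for $x^+$, reflect the sector $\Sigma$ below in the real axis.
Points of $\Ra$ can be approximated from the side $u<u_1$. So it suffices to
take maps $f_j\to f_0$ in $\E$ with $u(f_j)<u_1$, $u(f_j)\to u_1$ and
$x^-(f_j)\to y$, and to prove that $y$ is parabolic. We have $f_0^n(y)=y$, and
$y$ is not attracting. By (P1), it remains to exclude the case when $y$ is
repelling.

There is $\rho>0$ such that, for all large $j$ and all $\al'$ in the orbit of
$\al$, the arc $[\al',\al'+\rho]$ avoids $u(f_j)$ and $u(f_j)+\frac13$. Thus a
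slit \eqref{e:slit} with $\vartheta\ge\al$ has
$\vartheta-\al>3^{-i_0}\rho$. Its length is $3^{-i_0}h(f_j)$, and
$h(f_j)\to0$. Therefore, for large $j$, the map
$\Psi_j(w)=\psi_{f_j}(w+2\pi i\al)$ is holomorphic on the sector
$\Sigma=\{0<\arg w<\pi/3\}$ and along its sides. It satisfies
\[
f_j^n(\Psi_j(w))=\Psi_j(3^nw),\qquad g_{f_j}(\Psi_j(w))=\Rea w.
\]
Set $\omega=e^{\pi i/6}$. The map $\Psi_j$ is bounded near $0$ and tends to
$x^-(f_j)$ along the real axis. By Lindel\"of's theorem,
$\Psi_j(r\omega)\to x^-(f_j)$ as $r\to0$. In the same way
$\Psi_0(r\omega)\to z_0$, where $\Psi_0$ is the corresponding map for $f_0$.

Assume that $y$ is repelling. Choose $\kappa>1$ and a closed disk $\Delta$
centered at $y$ on which $|f_0^n(z)-y|\ge\kappa|z-y|$. Let $r_j$ be the
smallest $r>0$ with $\Psi_j(r\omega)\in\partial\Delta$. The second identity
above shows that the numbers $r_j$ are bounded, and that the maps
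$\Psi_j(r_jw)$ are locally uniformly bounded on $\Sigma$. Passing to a
subsequence, assume that $r_j\to r_\infty$ and $\Psi_j(r_jw)\to\Psi(w)$. The
curve $\Gamma(r)=\Psi(r\omega)$, $0<r\le1$, lies in $\Delta$, has
$\Gamma(1)\in\partial\Delta$, and satisfies
$f_0^n(\Gamma(3^{-n}r))=\Gamma(r)$. Hence $\Gamma(r)\to y$ as $r\to0$, and
$\Psi$ is not constant. Consider two cases.

(a) \emph{We have $r_\infty>0$.} Then $\Psi(w)=\Psi_0(r_\infty w)$ near
infinity, by continuity of the B\"ottcher coordinate, and hence on all of
$\Sigma$. This gives $y=z_0$, a contradiction.

(b) \emph{We have $r_\infty=0$.} Then $g_{f_0}\circ\Psi=0$. So the domain
$\Psi(\Sigma)$ lies in a bounded Fatou component $U$ with $f_0^n(U)=U$. Its
points are limits of escaping points of the maps $f_j$, so $U$ is not in the
basin of the marked cycle. By (P1), $U$ is a component of the immediate
parabolic basin. An attracting petal in $U$ contains an $f_0^n$-invariant curve
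$\Gamma'$ that ends at a parabolic point. Thus $\Gamma$ and $\Gamma'$ end at
different points of $\partial U$. By \cite[Proposition 2.14]{pom92}, their
images under a conformal map $U\to\D$ end at different points of the unit
circle. By invariance, both of these points are fixed by the map in (P3), a
contradiction.
\end{proof}

\subsection{The description of the algorithm}

Let $n\ge2$ divide $N$, and let $X$ be a non-marked cycle of $\hf$ of period
$n$. Its itinerary is a cyclic word of length $n$. The number of letters $l$ in
this word is the \emph{weight} of $X$. It is positive, since $X\ne\{\gamma\}$.

\begin{definition}
The cycle $X$ is \emph{good} if its itinerary has no letter $s$, or if one of
its longest blocks of letters $s$ is preceded by a point of $E_1$.
\end{definition}

By Lemma \ref{l:tau}(2), at least one of the cycles $X$ and $\tau(X)$ is good.
The next theorem is the inductive step of the algorithm.

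\begin{theorem}\label{t:flip}
Let $X$ be a good cycle of period $n$ and weight $m$. If $m\ge2$, then $X$ is
linked with a cycle of period $n$ and weight $m-1$. If $m=1$, then $G_0$
contains a rotation of $X$.
\end{theorem}

\begin{proof}
By Lemma \ref{l:code}, an orbit $\mathcal O\subset(0,1)$ of angles of period
$n$ lands on $X$. Let $\al$ be the smallest angle of $\mathcal O$ greater than
$\frac13$, that is, the one closest to the critical endpoint $\hu+\frac13$ from
the long side. Set $u_1=\al-\frac13$; then $u_1>\hu$.

Let $k$ be the length of the longest block of zeros in the ternary expansions
of $\mathcal O$. We claim that all angles of $\mathcal O$ exceed $u_1$. If
$k=0$, this holds because $\al$ is the smallest of them. Let $k\ge1$. Since $X$
is good, Lemma \ref{l:E} shows that some angle of $\mathcal O$ begins with the
digit $1$ followed by $k$ zeros. Then so does $\al$, and $u_1<3^{-k-1}$. No
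angle of $\mathcal O$ begins with $k+1$ zeros, so all of them exceed
$3^{-k-1}$. This proves the claim.

Now keep $h$ fixed and increase $u$ from $\hu$ to $u_1$. Neither $u$ nor
$u+\frac13$ meets $\mathcal O$ until $u+\frac13$ reaches $\al$. Hence the
continuation of $X$ along this path is the cycle of $x^-$. When $u$ passes
$u_1$, the angle $\al$ moves from $I_l$ to $I_s$, and the other angles of
$\mathcal O$ stay in their arcs. So the itinerary of $x^+$ is obtained from
that of $x^-$ by changing one letter $l$ to $s$ in each period. This letter is
followed by a longest block of letters $s$.

Let $m\ge2$. The new cyclic word still contains a letter $l$. It has a unique
longest block of letters $s$, of length at least $k+1$, so it is not a power of
a shorter word. Thus the cycle of $x^+$ has period $n$ and weight $m-1$, and
differs from the cycle of $x^-$. By Lemma \ref{l:coll}, both cycles tend to the
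parabolic cycle of $f_0$ along $\Ra$. Let the latter have period $n/q$. By
Theorem \ref{t:dh} and (P2), its points account for $n+n/q$ roots of
$f_0^n(z)-z$. Hence $2n\le n+n/q$, so $q=1$ and the multiplier is $1$. By Lemma
\ref{l:local}(1), a small loop around $f_0$ swaps the two cycles. Continuing
them back to $\hf$ gives the first statement.

Let $m=1$. Then the itinerary of $x^+$ consists of letters $s$, so
$x^+=\gamma$. By Lemma \ref{l:coll} and Theorem \ref{t:dh}, the parabolic cycle
of $f_0$ is a fixed point whose multiplier has order $n$, and the cycle of
$x^-$ tends to it. Lemma \ref{l:local}(2) gives a rotation of $X$.
\end{proof}

\begin{center} Linking algorithm \end{center}

Start with a non-marked cycle $X$ of period $n$ and weight at least $2$.

(1) If $X$ is good, replace it with the cycle $X'$ given by Theorem
\ref{t:flip}.

(2) If $X$ is not good, apply Theorem \ref{t:flip} to $\tau(X)$, obtain a cycle
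$X'$, and replace $X$ with $\tau^{-1}(X')$.

(3) Repeat until the weight is $1$.

\medskip

By Lemma \ref{l:tau}, each step lowers the weight by one and produces a cycle
linked with the previous one. By Lemmas \ref{l:code} and \ref{l:E}, there are
exactly two cycles of period $n$ and weight $1$. These are the landing cycles
$X_1$ and $X_2$ of the angles with ternary periods $10\dots0$ and $20\dots0$.
The cycle $X_1$ is good, and $\tau$ interchanges $X_1$ and $X_2$.

\begin{theorem}\label{t:per}
We have $G_0=A_0$.
\end{theorem}

\begin{proof}
Let $n$ divide $N$. We first show that all non-marked cycles of period $n$ are
linked. There are three cases.

(a) \emph{We have $n\ge2$ and $(n,p)\ne(2,2)$.} By the algorithm, every cycle
is linked with $X_1$ or $X_2$. Lemma \ref{l:tau}(3) provides a cycle $X$ with
$\tau(X)=X$. It is linked with one of $X_1$, $X_2$. Applying $\tau$, we see
that it is linked with the other one too.

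(b) \emph{We have $n=p=2$.} There are only two non-marked cycles of period $2$.
The polynomial $4z^3-5z^2+1$ has the critical cycle $\{0,1\}$, so it is
affinely conjugate to a map in $\mathcal S_2$. The roots of $8z^2-6z-1$ form a
cycle of this polynomial with multiplier $1$. Lemma \ref{l:local}(1) applies.

(c) \emph{We have $n=1$.} There are at most three non-marked fixed points. So
it suffices to link each of them, say $x$, with another one. The multiplier
$\la=3(x-a)(x+a)$ is a regular function on $C_x$, and it has a zero by
Corollary \ref{c:zeros}. Near every puncture the free critical point escapes,
so $|\la|>1$ there. Hence $\la$ is not constant. By the open mapping theorem,
its values at the punctures have modulus greater than $1$. Thus $\la$ takes the
value $1$ at a point of $C_x$, and Lemma \ref{l:local}(1) applies.

So the swaps realize all permutations of the non-marked cycles of period $n$.
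If $n\ge2$, then $G_0$ contains a rotation of $X_1$ by Theorem \ref{t:flip}.
Conjugating it by swaps gives a rotation of each of these cycles. Together, the
swaps and rotations generate all elements of $A_0$ supported on the points of
period $n$. The group $A_0$ is the product of these subgroups over all divisors
$n$ of $N$.
\end{proof}

\section{Preperiodic points}

It remains to pass from $P_0$ to $P_k$. We will use the following observation.

\begin{remark}\label{r:simple}
A superattracting periodic point is a simple root of every equation $f^m(z)=z$
that it satisfies. Hence two periodic points of $\ff$ that take the same
superattracting value at some point of $C_y$ coincide identically.
\end{remark}

\begin{Lemma}\label{l:mis}
Let $y\ne-2a$ be a point of $\ff$ of preperiod $k\ge1$. Then there is a point
of $C_y$ at which $y=-a$ and $-a$ has preperiod $k$.
\end{Lemma}

\begin{proof}
Let $x$ be the periodic point of $\ff$ with $\ff^k(x)=\ff^k(y)$. It is a
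forward image of $y$. Set $x_j=\ff^j(x)$ and $y_j=\ff^j(y)$.

Let $k=1$. Then $x\not\equiv a$, because $y\ne-2a$. By Corollary \ref{c:zeros},
we have $x=2a$ at some point of $C_y$. At this point $a\ne0$, by Remark
\ref{r:simple}. So $x$ is the simple preimage of $b$ there, and $y=-a$. As
$-a\ne x$ has the same image as the periodic point $x$, it has preperiod $1$.

Let $k\ge2$. Consider a zero $O\in C_y$ of $y+a$ at which $-a$ has preperiod
less than $k$. We claim that
\begin{equation}\label{e:ord}
\ord_O(y+a)<\ord_O(x+a).
\end{equation}
At $O$, the points $y_{k-1}$ and $x_{k-1}$ are periodic and have the same
image, so they coincide. They are distinct preimages of $x_k$ under $\ff$, so
their common value is a critical point. If this value is $a$, then
$x_{k-1}\equiv a$ by Remark \ref{r:simple}; hence $y_{k-1}\equiv-2a$ and
$a(O)=0$. In either case the common value is $-a$. Thus $y=-a$ is periodic at
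$O$, and therefore $x=y=x_{k-1}=-a$ at $O$. By Remark \ref{r:simple},
$x_{k-1}\equiv x$.

Set $e=y_{k-1}-x$. From $\ff(x+e)=\ff(x)$ and $e\not\equiv0$ we get
\[
e^2+3xe+3(x-a)(x+a)=0.
\]
If $a(O)\ne0$, then $x-a$ does not vanish at $O$, and so
$\ord_O(x+a)\ge\ord_O e$. If $a(O)=0$, then $x\equiv a$ and $e=-3a$, and the
same inequality holds. On the other hand,
\[
y_{j+1}-x_{j+1}=(y_j-x_j)(y_j^2+y_jx_j+x_j^2-3a^2).
\]
The last factor is regular, and for $j=0$ it vanishes at $O$. Since $k\ge2$,
it follows that $\ord_O e>\ord_O(y-x)$. Hence $\ord_O(x+a)>\ord_O(y-x)$, which
implies \eqref{e:ord}.

By Corollary \ref{c:zeros}, the functions $y+a$ and $x+a$ have the same
positive number of zeros on $C_y$. So \eqref{e:ord} cannot hold at all zeros of
$y+a$. At a zero where it fails, $-a$ has preperiod $k$.
\end{proof}

\begin{theorem}\label{t:all}
For every $k\ge0$ we have $G_k=A_k$.
\end{theorem}

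\begin{proof}
The case $k=0$ is Theorem \ref{t:per}. Let $k\ge1$ and $G_{k-1}=A_{k-1}$. It
suffices to show that $G_k$ contains the kernel of the restriction
$A_k\to A_{k-1}$. This kernel is the product of the symmetric groups of the
sets $\ff^{-1}(z)\sm P_{k-1}$, where $z\in P_{k-1}$. Each of these sets has at
most three elements, and the one containing $-2a$ is a singleton.

Let $y\in P_k\sm P_{k-1}$ be different from $-2a$. Since $C_y$ is connected, we
can continue $y$ to a neighborhood of the point given by Lemma \ref{l:mis}. By
Lemma \ref{l:local}(3), $G_k$ contains a transposition of $y$ with another
preimage of $\ff(y)$. On a set with at most three elements, transpositions that
together move every element generate the symmetric group. This completes the
induction.
\end{proof}

\begin{proof}[Proof of the Main Theorem]
The point $b$ is not preperiodic for $\ff$, since it escapes for maps in $\E$.
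Hence $v$ is the only preperiodic point with exactly two preimages. A
permutation $\sigma$ commuting with $\ff$ therefore fixes $v$, and with it the
marked cycle. So $\sigma$ restricts to an element of $A_k$ for all $k$ and $N$.
By Theorem \ref{t:all}, each of these restrictions is induced by a Galois
automorphism. By compactness of the Galois group, so is $\sigma$.

In particular, the Galois group acts on the non-marked points of period $n$ as
the full wreath product. This action is transitive, so $Y_{p,n}$ is
irreducible.
\end{proof}

Finally, any number of preperiodic points can be marked at once.

\begin{corollary}
Let $\Pi$ be a finite forward invariant set of preperiodic points of $\ff$ that
contains the marked cycle. Then the Galois group acts transitively on the
injective maps $\Pi\to\ol\K$ that commute with $\ff$ and fix $a$. In other
words, the curve of maps in $\Sp$ with a marked copy of the portrait $\Pi$ is
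irreducible.
\end{corollary}

\begin{proof}
Such a map extends to a permutation of all preperiodic points commuting with
$\ff$. Indeed, extend it first to the remaining cycles, and then to preimages
level by level. This is possible because every preperiodic point other than $v$
has exactly three preimages. Now apply the Main Theorem.
\end{proof}

\end{document}
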